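\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\partial}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\title{Uniqueness in inverse backscattering and fixed angle scattering for piecewise analytic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let an acoustic medium in $\R^d$, $d\ge2$, be homogeneous outside a bounded set, and let its sound speed be real-analytic on each of finitely many unknown pieces. We ask whether the sound speed is determined by the backscattering amplitude, or by the scattering amplitude for one incident direction. For backscattering we prove global uniqueness for speeds of class $C^{1,1}$, if the pieces are polyhedra or are separated by disjoint closed analytic hypersurfaces. Splines with unknown knots are an example. For one incident direction we prove global uniqueness for the second kind of partition, and the speed may jump. No smallness, monotonicity, convexity or non-trapping condition is imposed. The backscattering result also holds for discontinuous Schr\"odinger potentials, and one incident direction determines a piecewise analytic potential on an arbitrary unknown subanalytic partition.
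\end{abstract}

\section{Introduction}

In an inverse scattering problem one sends plane waves into a medium and tries to identify the medium from the scattered waves. The full scattering amplitude in $\R^d$ depends on $2d-1$ variables, and the unknown coefficient on only $d$. In radar, sonar and seismic imaging one often has much less. Either the echo is recorded only in the direction from which the wave came ({\it backscattering}), or only one incident direction is used ({\it fixed angle scattering}). Both sets of data depend on $d$ variables, and whether they determine the medium are long-standing questions.

In this paper we answer these questions for several classes of piecewise analytic media with unknown interfaces. For the conductivity equation with all boundary measurements, uniqueness for piecewise analytic media goes back to Kohn and Vogelius \cite{KV}; see \cite{Ca, OA} for the recent state of that overdetermined problem. Our main interest is in the sound speed. It bends the rays, so that caustics and trapping can occur, and we do not exclude either.

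For the sound speed, Stefanov and Uhlmann \cite{SU} proved uniqueness from backscattering data near a constant speed. With one incident direction, speeds close to a constant are treated in \cite{MPS}, and \cite{ORS} shows that fixed angle data distinguish the homogeneous medium from the others. Piecewise constant speeds on nested convex polyhedra, or on suitable known cells, are recovered from one wave in \cite{BL}. More is known for potentials. For backscattering there are generic local results \cite{ER, St2}, uniqueness for ordered pairs \cite{St1} and for angularly controlled differences \cite{RU}, and recovery of conormal singularities \cite{GU, Jo}. For fixed angle scattering, Rakesh and Salo \cite{RS1, RS2} proved uniqueness from two opposite directions, and from one direction under a symmetry or control condition. We do not know of an earlier global uniqueness theorem, for either set of data, that covers a dense class of sound speeds. We do not settle the problems for arbitrary smooth coefficients.

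Our plan comes from the work of C\^arstea, Honda and Nakamura \cite{CHN} on piecewise homogeneous anisotropic elasticity. They pass to regions common to two unknown partitions. They then carry out a {\it boundary determination}, which rests on the fact that a quantity depending analytically on a direction is known once it is known on an open set of directions. Finally they move the data inwards by an {\it interior determination}. We also pass to common regions, and we work at the boundary of the set $S$ where the two media differ. The analytic quantity is the Laplace transform of the leading term of the difference, and the directions are the normals of $S$.

The interior determination of \cite{CHN} uses Runge approximation, which needs more solutions than our data provide. We replace it by continuation to a large imaginary wave number. There the total field is positive and its logarithm is uniformly semiconcave. This lets us follow one wave up to its first contact with $S$, without any geometrical optics construction.

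Several of the tools are borrowed. Large real exponents and first contact points are the basis of Ikehata's enclosure method \cite{Ik1, Ik2}. Laplace transforms over cones are used in corner scattering \cite{BPS}. The logarithmic limit and the semiconcavity estimate are classical in the study of small diffusion \cite{Va, Li}, and the choice of a point in Section \ref{sec-fixed} is in the spirit of Ekeland's principle \cite{Ek}.

Section \ref{sec-setup} contains the definitions and the statements. The boundary determination, Proposition \ref{bd}, is proved in Section \ref{sec-boundary}. In Section \ref{sec-proofs} we study the total field at imaginary wave numbers and prove Theorems \ref{thm-back} and \ref{thm-fixed}.

\section{Setup and main results}\label{sec-setup}

Let $d\ge2$, and let $B\subset\R^d$ be the open ball of radius $R$ about the origin. Let $n$ and $V$ be bounded real functions such that $n\ge c^2$ for some $c>0$, and such that $n-1$ and $V$ have compact support in $B$. For $k>0$ and $\omega\in\Sp$, the total field $u=u(x;k,\omega)$ is the solution of
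\begin{equation}
\Delta u+k^2nu-Vu=0\quad\text{in }\R^d
\end{equation}
for which $u-e^{ik\omega\cdot x}$ is outgoing. Equivalently,
\begin{equation}\label{LS}
u=e^{ik\omega\cdot x}+\mathcal R(k)(Wu),\qquad W=k^2(n-1)-V,
\end{equation}
where $\mathcal R(k)=(-\Delta-k^2)^{-1}$ is the outgoing free resolvent. Up to a factor depending only on $k$ and $d$, the far field pattern in the direction $\theta\in\Sp$ is
\begin{equation}
A(k,\theta,\omega)=\int e^{-ik\theta\cdot x}\,W(x)\,u(x;k,\omega)\,dx .
\end{equation}
In the {\it acoustic problem} $V=0$ and the unknown is $n$, the sound speed being $n^{-1/2}$. In the {\it Schr\"odinger problem} $n=1$ and the unknown is $V$.

Let $f$ stand for $n-1$ or $V$. We call the medium {\it piecewise analytic} if there are finitely many disjoint, bounded, connected open sets $D_\alpha$ such that $f=0$ outside $\bigcup\overline{D_\alpha}$, and $f|_{D_\alpha}$ extends real-analytically to a neighborhood of $\overline{D_\alpha}$. Functions that agree almost everywhere are identified. We distinguish three cases:
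\begin{itemize}
\item[{\it i)}] Each $D_\alpha$ is the interior of a convex polytope.
\item[{\it ii)}] The $D_\alpha$ are the bounded components of $\R^d\setminus\Gamma$, where $\Gamma$ is a finite disjoint union of compact connected real-analytic hypersurfaces without boundary.
\item[{\it iii)}] Each $D_\alpha$ is a subanalytic subset of $\R^d$ (see \cite{BM}).
\end{itemize}
Case {\it i)} covers nonconvex polyhedra by subdivision, and case {\it iii)} contains the other two. We compare two media, indexed by $j=1,2$, which belong to the same problem and the same case. Their partitions need not be related in any way.

\begin{thm}\label{thm-back}
Consider two piecewise analytic media in case {\it i)} or in case {\it ii)}. In the acoustic problem assume also that $n_1,n_2\in C^{1,1}(\R^d)$. If
\[
A_1(k,-\omega,\omega)=A_2(k,-\omega,\omega)
\]
for all $(k,\omega)$ in a nonempty open subset of $(0,\infty)\times\Sp$, then the two media are equal.
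\end{thm}

The second theorem needs no continuity across the interfaces.

\begin{thm}\label{thm-fixed}
Consider two piecewise analytic media, either for the acoustic problem in case {\it ii)}, or for the Schr\"odinger problem in case {\it iii)}. Fix any $\omega\in\Sp$. If
\[
A_1(k,\theta,\omega)=A_2(k,\theta,\omega)
\]
for all $(k,\theta)$ in a nonempty open subset of $(0,\infty)\times\Sp$, then the two media are equal.
\end{thm}

From now on $q$ denotes $n_1-n_2$ or $V_1-V_2$, and $S$ is the essential support of $q$. We call $\nu\in\Sp$ an {\it inner normal} of $S$ at $x_0\in S$ if
\[
\nu\cdot(x-x_0)\ge-o(|x-x_0|)\quad\text{as }x\to x_0,\ x\in S .
\]
The following boundary determination says that, for almost all normals, the positive and negative parts of $q$ cannot cancel against an exponential weight. It asks very little of the weight and may be useful elsewhere.

\begin{prop}\label{bd}
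In case {\it i)} or {\it ii)} there is a set $E\subset\R^d\times\Sp$, of $(d-1)$-dimensional Hausdorff measure zero, with the following property. Let $\nu$ be an inner normal of $S$ at $x_0$, with $(x_0,\nu)\notin E$. Let $\psi_\tau\in C^1(\R^d)$ and $b_\tau\in L^\infty(S)$ be real, and assume that
\begin{enumerate}
\item $\psi_\tau\to\psi$ locally uniformly and $b_\tau\to1$ uniformly as $\tau\to\infty$;
\item $x_0$ is the only minimum point of $\psi$ on $S$;
\item $\nabla\psi_\tau(x)\to a\nu$ as $(x,\tau)\to(x_0,\infty)$, for some $a>0$.
\end{enumerate}
Then $\int_S q\,b_\tau e^{-\tau\psi_\tau}dx\ne0$ for all large $\tau$.
\end{prop}

\begin{remark}
Case {\it i)} of Theorem \ref{thm-back} includes all positive $n$ for which $n-1$ is a compactly supported $C^1$ spline, with any knots and any degree. These approximate every smooth $n$ in the $C^1$ norm. In this case the proof uses only the structure of $q$, so the two media may share an arbitrary unknown $C^{1,1}$ background.
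\end{remark}

We close the section with a note on the hypotheses of Theorem \ref{thm-back}. The condition $n\in C^{1,1}$ gives semiconcavity and prevents rays from branching. Case {\it iii)} is left out because Proposition \ref{bd} fails at cusps. In the plane, let $q=x_2$ on the set $\{0<x_1<1,\ |x_2|<x_1^2\}$ and $q=0$ elsewhere. For every $\nu$ with $\nu_1>|\nu_2|$,
\[
t_\tau:=\int qe^{-\tau\nu\cdot x}dx\Big/\int|q|e^{-\tau\nu\cdot x}dx=O(\tau^{-1}),
\]
and the integral in the proposition vanishes for $\psi_\tau=\nu\cdot x$ and $b_\tau=1-t_\tau\operatorname{sgn}q$.

\section{Determination at the boundary}\label{sec-boundary}

This section proves Proposition \ref{bd}. By assumptions 1 and 2, for every neighborhood $U$ of $x_0$ the integral over $S\setminus U$ is $O(e^{-\tau(\psi(x_0)+\eta)})$ for some $\eta>0$. So it is enough to find one $U$ for which
\begin{equation}\label{lower}
\Big|\int_{S\cap U}q\,b_\tau e^{-\tau\psi_\tau}dx\Big|\ge e^{-\tau(\psi(x_0)+o(1))}.
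\end{equation}
We say that $q$ {\it has one sign} near a point if $q\ge0$ a.e., or $q\le0$ a.e., in a neighborhood of it. If $q$ has one sign near $x_0$, then \eqref{lower} holds. Indeed, since $x_0\in S$, every neighborhood of $x_0$ contains a set of positive measure on which $|q|$ has a positive lower bound.

We begin with case {\it ii)}. Let $\Gamma_1,\Gamma_2$ be the interfaces of the two media, and call a component of $\Gamma_1$ or of $\Gamma_2$ a {\it sheet}. At most two sheets pass through any point. By analytic continuation, distinct sheets have no open piece in common. If the two analytic functions which represent $f_j$ on the two sides of a sheet of $\Gamma_j$ agree near one of its points, then they agree near the whole sheet, and we delete that sheet from $\Gamma_j$. After this, $f_j$ is not analytic near any point of $\Gamma_j$. Since $q$ is analytic off $\Gamma_1\cup\Gamma_2$, we have $\pr S\subset\Gamma_1\cup\Gamma_2$. Define the closed set
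\[
Z=\{x\in\pr S:\ q\text{ does not have one sign near }x\}.
\]

\begin{lem}\label{sheets}
Let $x\in\pr S$ and let $\Sigma$ be a sheet through $x$. Then near $x$ we have $\Sigma\subset S$, and $Z\cap\Sigma$ lies in the zero set of an analytic function $h\not\equiv0$ on $\Sigma$.
\end{lem}

\begin{proof}
Suppose that $\Sigma$ is the only sheet through $x$. Near $x$, the function $q$ is analytic on each side of $\Sigma$, and it does not vanish identically on both. So one closed side lies in $S$. Suppose next that there is a second sheet $\Sigma'$. Then $\Sigma$ belongs to only one medium and $\Sigma'$ only to the other. At the points of $\Sigma\setminus\Sigma'$ near $x$ exactly one of $f_1,f_2$ is analytic, so these points lie in $S$. They are dense in $\Sigma$ near $x$. This proves the first assertion.

In a small ball about $x$, the function $q$ is represented on the common regions by at most four functions $g$, each analytic in the whole ball. Take analytic coordinates in which $\Sigma=\{t=0\}$. Write each $g\not\equiv0$ as $t^mg_0$, with $m\ge0$ and $g_0|_\Sigma\not\equiv0$. Let $h$ be the product of the functions $g_0|_\Sigma$ and, if $\Sigma'$ is present, of the restriction to $\Sigma$ of a defining function of $\Sigma'$. Let $y\in\pr S\cap\Sigma$ with $h(y)\ne0$. On each side of $\Sigma$ near $y$, either $q$ vanishes identically or it has a strict sign. As $y\in\pr S$, it vanishes on one side. Hence $y\notin Z$.
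\end{proof}

Let $E$ consist of the pairs $(x,\nu)$ with $x\in Z$ and $\nu$ normal to a sheet through $x$. By Lemma \ref{sheets}, $E$ has $(d-1)$-dimensional measure zero. If $\nu$ is an inner normal at $x_0$, then $x_0\in\pr S$. Moreover $\nu$ is normal to each sheet through $x_0$, because that sheet lies locally in $S$. Thus $(x_0,\nu)\notin E$ implies $x_0\notin Z$, and \eqref{lower} follows. This settles case {\it ii)}.

\medskip
In case {\it i)} the normals at an edge or a vertex form a set of positive measure, so points where $q$ changes sign cannot be discarded. We take as common regions the chambers into which $\R^d$ is cut by the hyperplanes of all facets of both partitions. Then $S$ is the union of the closed chambers on which $q\not\equiv0$. The boundary $\pr S$ is a finite union of relatively open convex faces of this arrangement.

Fix such a face $F$, of dimension $l<d$. Choose orthogonal coordinates $x=(x',x'')\in\R^l\times\R^{d-l}$ with $F\subset\{x''=0\}$. If $l=0$, the variable $x'$ and integration in it are to be omitted. Near any point of $F$, the chambers that lie in $S$ coincide with sets $\R^l\times K_i$, where the $K_i$ are disjoint open cones depending only on $F$. On the $i$-th chamber $q=g_i$, with $g_i\not\equiv0$ analytic near $F$.

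Let $m$ be the least order of an $x''$-derivative of some $g_i$ which does not vanish identically on $F$. Then, locally uniformly in $x'\in F$,
\begin{equation}\label{taylor}
g_i(x',x'')=P_i(x',x'')+O(|x''|^{m+1}).
\end{equation}
Here the $P_i$ are homogeneous polynomials of degree $m$ in $x''$, with coefficients analytic on $F$, and they are not all zero.

Put $K=\bigcup\overline{K_i}$ and $K^*=\{\xi:\xi\cdot y\ge0\text{ for all }y\in K\}$. The inner normals at points of $F$ are the unit vectors $(0,\xi)$ with $\xi\in K^*$. For $x'\in F$ and $\xi$ in the interior $O$ of the convex cone $K^*$, set
\begin{equation}
L(x',\xi)=\sum_i\int_{K_i}P_i(x',y)\,e^{-\xi\cdot y}\,dy .
\end{equation}

\begin{lem}\label{laplace}
The zero set of $L$ is conic in $\xi$ and has Lebesgue measure zero in $F\times O$.
\end{lem}

\begin{proof}
We may assume $O\neq\emptyset$. The function $L$ is homogeneous in $\xi$ and real-analytic on the connected set $F\times O$. So we only have to exclude $L\equiv0$. Choose $x'$ with some $P_i(x',\cdot)\ne0$. If $L(x',\cdot)$ vanished on $O$, its holomorphic extension would vanish on $O+i\R^{d-l}$. For $\xi\in O$, the nonzero integrable function $\sum_i1_{K_i}(y)P_i(x',y)e^{-\xi\cdot y}$ would then have zero Fourier transform, which is impossible.
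\end{proof}

Let $E$ consist, for all faces $F$, of the pairs $((x',0),(0,\xi))$ with $x'\in F$ and $|\xi|=1$ such that either $\xi\in\pr K^*$, or $\xi\in O$ and $L(x',\xi)=0$. The manifold $F\times\mathbb S^{d-l-1}$ has dimension $d-1$, and the boundary of a convex cone is a null set. By Lemma \ref{laplace}, $E$ has $(d-1)$-dimensional measure zero.

Now let $x_0=(x_0',0)\in F$ and $a\nu=(0,\xi)$ be as in the proposition. Then $L(x_0',\xi)\ne0$, and $\xi\cdot y\ge2\kappa|y|$ on $K$ for some $\kappa>0$. Choose $\delta>0$ so small that on $\{|x'-x_0'|<\delta,\ |x''|<\delta\}$ the local description of $S$ is valid and $|\nabla\psi_\tau-a\nu|\le\kappa$ for large $\tau$. Put
\[
I_\tau(x')=\tau^{m+d-l}e^{\tau\psi_\tau(x',0)}\int_{K\cap\{|x''|<\delta\}}q\,b_\tau e^{-\tau\psi_\tau}dx'' .
\]
After the substitution $x''=y/\tau$, the integrand on $K_i\cap\{|y|<\tau\delta\}$ becomes
\[
\tau^mg_i(x',y/\tau)\;b_\tau(x',y/\tau)\;e^{-\tau(\psi_\tau(x',y/\tau)-\psi_\tau(x',0))}.
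\]
By \eqref{taylor} it is bounded by $C|y|^me^{-\kappa|y|}$. By assumption 3 it tends to $P_i(x_0',y)e^{-\xi\cdot y}$ as $(x',\tau)\to(x_0',\infty)$. Hence $I_\tau(x')\to L(x_0',\xi)$. So there is $\delta'\in(0,\delta)$ such that $I_\tau(x')/L(x_0',\xi)\ge1/2$ for $|x'-x_0'|<\delta'$ and large $\tau$. With $U=\{|x'-x_0'|<\delta',\ |x''|<\delta\}$, the left side of \eqref{lower} is at least
\[
\tfrac12|L(x_0',\xi)|\,\tau^{-(m+d-l)}\int_{|x'-x_0'|<\delta'}e^{-\tau\psi_\tau(x',0)}dx'\ \ge\ e^{-\tau(\psi(x_0)+o(1))}.
\]
This completes the proof of Proposition \ref{bd}.

\section{Proof of Theorems \ref{thm-back} and \ref{thm-fixed}}\label{sec-proofs}

We assume that $S\ne\emptyset$ and derive a contradiction.

\subsection{Notation and imaginary wave numbers}

Let $G$ be the unbounded component of $\R^d\setminus S$. For $t>0$ let $\Phi_t>0$ be the convolution kernel of $(-\Delta+t^2)^{-1}$. Its integral over the hyperplane $\{\omega\cdot z=s\}$ is $e^{-t|s|}/(2t)$. Also $\Phi_t(z)=e^{-t(|z|+o(1))}$ as $t\to\infty$, uniformly on compact subsets of $\R^d\setminus\{0\}$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

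\begin{lem}\label{continuation}
For all large $\tau$, equation \eqref{LS} for the $j$-th medium with $k=i\tau$ has a unique solution $u_j$. Under the hypotheses of Theorem \ref{thm-back},
\begin{equation}\label{orth}
\int q\,u_1u_2\,dx=0\quad\text{for every }\omega\in\Sp .
\end{equation}
Under the hypotheses of Theorem \ref{thm-fixed}, $u_1=u_2$ on $\overline G$ for the given $\omega$.
\end{lem}

\begin{proof}
The operator $\mathcal R(k)W$ is compact on $L^2(B)$ and holomorphic in the sector $-\pi/4<\arg k<3\pi/4$. For $k>0$, the operator $I-\mathcal R(k)W$ is invertible, by Rellich's lemma and unique continuation (see \cite{CK}). For $k=i\tau$ with $\tau$ large it is invertible because $-\Delta+\tau^2n+V$ is positive. By the analytic Fredholm theorem, the inverse is holomorphic outside a discrete set which contains none of these points. Outside that set $A$ is holomorphic in $k$ and real-analytic in $\theta$ and $\omega$.

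In Theorem \ref{thm-back} the backscattering amplitudes therefore agree at $k=i\tau$ for all $\omega$. By \eqref{LS}, their difference is
\[
\int W_1u_1\big(u_2-\mathcal RW_2u_2\big)-\int W_2u_2\big(u_1-\mathcal RW_1u_1\big)=\int(W_1-W_2)u_1u_2,
\]
since the kernel of $\mathcal R$ is symmetric. This gives \eqref{orth}.

In Theorem \ref{thm-fixed}, analyticity in $\theta$ and Rellich's lemma show that the total fields agree outside $\overline B$ for $k$ in an interval. By continuation the same holds for $k=i\tau$. The two fields solve the same equation in $G$, so they agree there by unique continuation. They are continuous, so they agree on $\overline G$.
\end{proof}

From now on $k=i\tau$. In the Schr\"odinger problem, $r=e^{\tau\omega\cdot x}u$ satisfies
\[
r(x)=1-\int_B\Phi_\tau(x-y)e^{\tau\omega\cdot(x-y)}V(y)r(y)\,dy .
\]
Integrating first over the hyperplanes normal to $\omega$, we see that the integral operator has norm at most $R\|V\|_\infty/\tau$ on $L^\infty(B)$. Therefore
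\begin{equation}\label{born}
u=e^{-\tau\omega\cdot x}\big(1+O(\tau^{-1})\big)\quad\text{uniformly in }B .
\end{equation}
The next two lemmas take the place of \eqref{born} in the acoustic problem.

\subsection{Lemmas on the acoustic field}

\begin{lem}\label{limit}
Let $V=0$. Then $u>0$, and the functions $\varphi_\tau=-\tau^{-1}\log u$ are uniformly Lipschitz and locally uniformly bounded as $\tau\to\infty$. Let $\varphi$ be a locally uniform limit along a sequence $\tau\to\infty$. Then
\begin{itemize}
\item[{\rm(a)}] $\varphi=\omega\cdot x$ where $\omega\cdot x\le-R$, and $\varphi\ge-R$ elsewhere;
\item[{\rm(b)}] $|\nabla\varphi|^2\le n$ almost everywhere;
\item[{\rm(c)}] if $\chi\in C^2$ and $\varphi-\chi$ has a local minimum at $x$, then
\[
|\nabla\chi(x)|^2\ge\operatorname*{ess\,liminf}_{y\to x}n(y).
\]
\end{itemize}
\end{lem}

\begin{proof}
The function $v=u-e^{-\tau\omega\cdot x}$ tends to zero at infinity and solves
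\[
(-\Delta+\tau^2n)v=\tau^2(1-n)e^{-\tau\omega\cdot x}.
\]
The maximum principle gives $|v|\le Ce^{\tau R}$. Applied to $u$ itself, it gives $u\ge0$. Harnack's inequality and the interior gradient estimate on balls of radius $1/\tau$ now give $u>0$ and $|\nabla u|\le C\tau u$. These bounds prove the first assertions and (a). We also have
\begin{equation}\label{HJ}
-\tau^{-1}\Delta\varphi_\tau+|\nabla\varphi_\tau|^2=n .
\end{equation}
Testing \eqref{HJ} with nonnegative functions and using weak lower semicontinuity gives (b).

In (c) we may assume that the minimum is strict. If the claim fails, then $|\nabla\chi|^2\le n-\epsilon$ a.e.\ in a small ball about $x$, for some $\epsilon>0$. For large $\tau$ we have there
\[
(-\Delta+\tau^2n)e^{-\tau\chi}=\big(\tau^2(n-|\nabla\chi|^2)+\tau\Delta\chi\big)e^{-\tau\chi}\ge0 .
\]
By comparison, $ue^{\tau\chi}$ takes its maximum over the closed ball on the boundary. In the limit, $\varphi-\chi$ takes its minimum on the boundary. This contradicts strictness.
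\end{proof}

For continuous $n$, let $d_n$ be the distance of the metric $n|dx|^2$, and let $H_\omega=\{\omega\cdot x\le-R\}$. The {\it first arrival time} is
\[
T(x;\omega)=\omega\cdot x\ \text{ on }H_\omega,\qquad T(x;\omega)=-R+d_n(x,H_\omega)\ \text{ elsewhere}.
\]
It is $1$-Lipschitz in $x$ with respect to $d_n$.

\begin{lem}\label{gradient}
Let $V=0$ and $n\in C^{1,1}$. Then $\varphi_\tau\to T=T(\cdot\,;\omega)$ locally uniformly. If $T$ is differentiable at $x_0$, then $\nabla\varphi_\tau(x)\to\nabla T(x_0)$ as $(x,\tau)\to(x_0,\infty)$.
\end{lem}

\begin{proof}
Let $\varphi$ be a limit as in Lemma \ref{limit}. By (a) and (b), $\varphi\le T$. For the converse fix $\lambda\in(0,1)$ and $M>0$, and let $\chi$ be a mollification of $\min(T,M)$. If the mollification is fine enough and $\epsilon>0$ is small, then $|\nabla(\lambda\chi-\epsilon\langle x\rangle)|^2<n$ everywhere. By (a), the function $\varphi-\lambda\chi+\epsilon\langle x\rangle$ attains its minimum over $\{\omega\cdot x\ge-R\}$. By (c) it does so on $\pr H_\omega$, where $\varphi=T=-R$. Letting $\epsilon\to0$ and removing the mollification, we get
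\[
\varphi+R\ge\lambda\big(\min(T,M)+R\big)\quad\text{on }\{\omega\cdot x\ge-R\}.
\]
Letting $\lambda\to1$ and $M\to\infty$ gives $\varphi=T$. So the whole family converges.

We next show that the $\varphi_\tau$ are uniformly semiconcave. Let $\mu\ge0$ satisfy $\pr_e^2n\le2\mu^2$ for all unit vectors $e$. Suppose first that $n$ is smooth. For fixed $\tau$, the function $w=\pr_e^2\varphi_\tau$ is bounded on $\R^d$, by the Harnack and Schauder estimates. Differentiating \eqref{HJ} twice gives
\[
-\tau^{-1}\Delta w+2\nabla\varphi_\tau\cdot\nabla w+2|\nabla\pr_e\varphi_\tau|^2\le2\mu^2 .
\]
At a maximum point of $w-\epsilon\langle x\rangle$ we have $|\nabla w|\le\epsilon$ and $\Delta w\le d\epsilon$. Hence $w^2\le\mu^2+C\epsilon$ at that point. Letting $\epsilon\to0$, we get $w\le\mu$ everywhere. Thus $\varphi_\tau-\mu|x|^2/2$ is concave.

For $n\in C^{1,1}$ we mollify $n$. This preserves the bound $2\mu^2$, and for fixed $\tau$ the total fields converge uniformly, by the maximum principle. So the concavity persists.

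Finally, if concave functions converge pointwise and the limit is differentiable at $x_0$, then their gradients at points tending to $x_0$ converge to the gradient of the limit at $x_0$ \cite[Theorem 24.5]{Ro}. This gives the last assertion.
\end{proof}

\subsection{Backscattering}

We show that for almost every direction the first contact with $S$ meets the conditions of Proposition \ref{bd}.

\begin{lem}\label{generic}
Let $S\subset B$ be compact and nonempty, and let $n_1,n_2\in C^{1,1}$ agree outside $S$. Let $E\subset\R^d\times\Sp$ have $(d-1)$-dimensional Hausdorff measure zero. For almost every $\omega$ there are $x_0\in S$ and an inner normal $\nu$ at $x_0$ such that $(x_0,\nu)\notin E$ and, for $j=1,2$:
\begin{enumerate}
\item $x_0$ is the only minimum point of $T_j(\cdot\,;\omega)$ on $S$;
\item $T_j(\cdot\,;\omega)$ is differentiable at $x_0$, with gradient $n_j(x_0)^{1/2}\nu$.
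\end{enumerate}
\end{lem}

\begin{proof}
Both metrics are complete and of class $C^{1,1}$. So shortest paths exist, they solve the geodesic equation, and the geodesic flow on $\R^d\times\Sp$ is locally Lipschitz.

Call a shortest path from $H_\omega$ to $S$ a {\it first ray}. It meets $S$ only at its endpoint, so it has the same length in both metrics. Therefore the first rays and the number $t(\omega)=\min_ST_j(\cdot\,;\omega)$ do not depend on $j$. The minimum points of $T_j$ on $S$ are the endpoints of the first rays.

A first ray leaves $H_\omega$ in the direction $\omega$, at a point $b-R\omega$ with $b\perp\omega$. We have $|b|\le R$, since otherwise the ray would miss $B$. Put $y=b-2R\omega$, so that $d_{n_1}(y,S)\le t(\omega)-\omega\cdot y$. If $|\omega'-\omega|\le1/3$, then $y\in H_{\omega'}$, and so
\[
t(\omega')\le T_1(y;\omega')+d_{n_1}(y,S)\le t(\omega)+(\omega'-\omega)\cdot y .
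\]
Hence $t$ is Lipschitz on $\Sp$, and it is differentiable almost everywhere. At a point of differentiability, the same inequality shows that the gradient of $t$ on the sphere equals $b$. So $b$ is unique. By uniqueness for the geodesic equation there is then only one first ray. Let $x_0$ be its endpoint and $\nu$ its Euclidean unit tangent there. This proves 1.

If $T_j$ is differentiable at $x\notin H_\omega$, its gradient is $n_j(x)^{1/2}$ times the unit tangent at $x$ of any shortest path from $H_\omega$ to $x$. As $x\to x_0$, these paths are precompact in $C^1$. Every limit is a shortest path to $x_0$, and hence it is the first ray. Thus the almost everywhere defined gradient of the Lipschitz function $T_j$ tends to $n_j(x_0)^{1/2}\nu$ at $x_0$. This proves 2. By 1 and 2, $\nu$ is an inner normal.

Finally, the geodesic of $n_1$ through $(x_0,\nu)$ has direction $\omega$ at time $-N$ for all large integers $N$. So the directions $\omega$ for which $(x_0,\nu)\in E$ lie in a countable union of locally Lipschitz images of $E$. This union is a null set in $\Sp$.
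\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-back}]
Take $E$ from Proposition \ref{bd}, and $\omega,x_0,\nu$ from Lemma \ref{generic}. In the acoustic problem put
\[
\psi_\tau=-\tau^{-1}\log(u_1u_2),\qquad b_\tau=1 .
\]
By Lemmas \ref{gradient} and \ref{generic}, the assumptions of the proposition hold with $\psi=T_1+T_2$. In the Schr\"odinger problem we have $T_j=\omega\cdot x$, and we put
\[
\psi_\tau=2\omega\cdot x,\qquad b_\tau=e^{2\tau\omega\cdot x}u_1u_2 .
\]
The assumptions hold by \eqref{born} and Lemma \ref{generic}. In both problems $\int qu_1u_2\,dx\ne0$ for large $\tau$, which contradicts \eqref{orth}.
\end{proof}

\subsection{One incident direction}\label{sec-fixed}

Now $\omega$ cannot be varied. On the other hand, we may compare the two fields at any point of $\overline G$. The following lemma tells us what point to look for.

\begin{lem}\label{test}
Let $n_2\ge c^2$. Suppose that, along a sequence $\tau\to\infty$, we have $u_1=e^{-\tau(\varphi+o(1))}$ uniformly on $S$, with $\varphi$ continuous. Let $p\in S$ be a point near which $q$ has one sign, and assume that
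\begin{equation}\label{exposed}
\varphi(x)+c|x-p|>\varphi(p)\quad\text{for all }x\in S\setminus\{p\}.
\end{equation}
Then $u_1(p)\ne u_2(p)$ for all large $\tau$ in the sequence.
\end{lem}

\begin{proof}
The difference $w=u_2-u_1$ decays at infinity and solves
\[
(-\Delta+\tau^2n_2+V_2)w=\sigma qu_1,
\]
where $\sigma=\tau^2$ in the acoustic problem and $\sigma=1$ in the Schr\"odinger problem. Let $q$ have one sign in the open ball $U$ about $p$. Write $w=w_0+w_1$, where $w_0$ is produced by the part of the source in $U$, and $w_1$ by the rest. For any $c'\in(0,c)$ and large $\tau$, we have $(c'\tau)^2\le\tau^2n_2+V_2\le(C\tau)^2$. The maximum principle gives
\[
|w_0|\ge\sigma\,\Phi_{C\tau}*(1_U|q|u_1),\qquad|w_1|\le\sigma\,\Phi_{c'\tau}*(1_{S\setminus U}|q|u_1).
\]
Since $p\in S$, the first bound yields $|w_0(p)|\ge e^{-\tau(\varphi(p)+o(1))}$. By compactness, \eqref{exposed} still holds on $S\setminus U$ with some $c'<c$ in place of $c$. The second bound then yields $|w_1(p)|\le e^{-\tau(\varphi(p)+\eta)}$ for some $\eta>0$ and large $\tau$. Hence $w(p)\neq0$.
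\end{proof}

By Lemma \ref{continuation}, Theorem \ref{thm-fixed} is proved once we find a point $p\in S\cap\overline G$ to which Lemma \ref{test} applies.

\begin{proof}[Proof of Theorem \ref{thm-fixed} for the Schr\"odinger problem]
By \eqref{born} we may take $\varphi=\omega\cdot x$ and $c=1$. Count the exterior of each partition as one of its pieces, and form the common regions by intersecting the pieces of the two media. Let $Q_\pm$ be the set of points of these regions where $\pm q>0$. The sets $Q_\pm$ are open, bounded and subanalytic, and $S=\overline{Q_+\cup Q_-}$.

The set $Y=\pr Q_+\cup\pr Q_-$ is compact, subanalytic and nowhere dense. By the triangulation theorem \cite[Proposition 8.2.5]{KS}, it has a finite triangulation whose open simplices are analytic submanifolds of dimension at most $d-1$. By Sard's theorem, almost every line parallel to $\omega$ misses the simplices of dimension at most $d-2$ and is transversal to the others. Choose such a line which meets $Q_+\cup Q_-$. Let $p$ be the point of $S$ on this line at which $\omega\cdot x$ is least.

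The half-line $\{p-s\omega:s>0\}$ misses $S$. This gives both $p\in\overline G$ and \eqref{exposed}. Near $p$, the set $Y$ is a smooth hypersurface, and each of its sides lies in $Q_+$, in $Q_-$, or outside $S$. The side which contains the half-line lies outside $S$. So $q$ has one sign near $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fixed} for the acoustic problem]
Let $n_1,n_2\ge c^2$, and let $\varphi$ be a limit from Lemma \ref{limit} for the first medium. Let $Z$ be the set defined in Section \ref{sec-boundary}. Choose $p$ to minimize
\[
\varphi(x)-\tfrac c2\dist(x,Z)
\]
over the compact set $\R^d\setminus G\supset S$. If $Z$ is empty we omit the second term. Then
\begin{equation}\label{ekeland}
\varphi(x)\ge\varphi(p)-\tfrac c2|x-p|\quad\text{on }\R^d\setminus G,
\end{equation}
which implies \eqref{exposed}.

Suppose that $p$ were an interior point of $\R^d\setminus G$. By \eqref{ekeland}, for small $\delta>0$ the function $\varphi+\frac{3c}4(|x-p|^2+\delta^2)^{1/2}$ would have a local minimum near $p$. This contradicts Lemma \ref{limit}(c). Hence $p\in\pr G\subset\pr S$. It remains to prove that $p\notin Z$.

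Suppose that $p\in Z$. Then by the choice of $p$,
\begin{equation}\label{kink}
\varphi(x)\ge\varphi(p)+\tfrac c2\dist(x,Z)\quad\text{on }S .
\end{equation}
Let $\Sigma$ be a sheet through $p$, taken from $\Gamma_1$ if $p\in\Gamma_1$. Let $\Pi$ be its tangent space at $p$, and let $\Pi_\pm$ be the two open half-spaces bounded by $\Pi$. As $r\to0$, the functions $n_1(p+rx)$ converge locally uniformly in $\Pi_\pm$ to constants $a_\pm^2$, with $a_\pm\ge c$. Along a sequence $r\to0$, the functions $(\varphi(p+rx)-\varphi(p))/r$ converge locally uniformly to some $\varphi_0$ with $\varphi_0(0)=0$.

Properties (b) and (c) of Lemma \ref{limit} pass to this limit, the latter because a strict local minimum persists under small uniform perturbations. Thus $\varphi_0$ is $a_\pm$-Lipschitz on $\overline{\Pi_\pm}$. Moreover, if $\varphi_0-\chi$ has a local minimum at $x$, then
\begin{equation}\label{super}
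|\nabla\chi(x)|\ge c,\qquad\text{and}\qquad|\nabla\chi(x)|\ge a_\pm\ \text{ if }x\in\Pi_\pm .
\end{equation}

Let $Z_0$ be the tangent cone of $Z$ at $p$, that is, the set of all limits of $(z_i-p)/r_i$ with $z_i\in Z$ and $r_i\downarrow0$. It is closed. It lies in the union, over the sheets through $p$, of the zero sets in their tangent spaces of the lowest order Taylor terms of the functions $h$ of Lemma \ref{sheets}. So $Z_0$ has $(d-1)$-dimensional measure zero. By the same lemma $\Sigma\subset S$ near $p$, and \eqref{kink} gives $\varphi_0\ge\frac c2\dist(\cdot,Z_0)$ on $\Pi$. In particular,
\begin{equation}\label{plane}
\varphi_0\ge0\text{ on }\Pi,\qquad\varphi_0(z)>0\text{ for some }z\in\Pi .
\end{equation}

By \eqref{super} with $\chi=0$, the origin is not a local minimum of $\varphi_0$. So there are points $y_i\to0$ with $\varphi_0(y_i)<0$. They do not lie on $\Pi$, and we may assume that they all lie in $\Pi_+$. Fix $\rho,\delta>0$ and $\lambda\in(0,1)$. For large $i$, minimize
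\[
\varphi_0(x)+\lambda a_+\Big(\big(|x-y_i|^2+\delta^2\big)^{1/2}-\delta\Big)
\]
over $\overline{\Pi_+}\cap\{|x|\le\rho\}$. The minimum is negative, as we see by taking $x=y_i$. By \eqref{plane} it is not attained on $\Pi$, and by \eqref{super} it is not attained in the interior. So it is attained at a point with $|x|=\rho$, and at that point $\varphi_0(x)\le-\lambda a_+(\rho-|y_i|-\delta)$.

Letting $i\to\infty$, $\delta\to0$ and $\lambda\to1$, we find $x_\rho\in\overline{\Pi_+}$ with $|x_\rho|=\rho$ and $\varphi_0(x_\rho)\le-a_+\rho$. For every $z\in\Pi$, the Lipschitz bound now gives
\[
\varphi_0(z)+\varphi_0(-z)\le a_+\big(|x_\rho-z|+|x_\rho+z|-2\rho\big)\le a_+|z|^2/\rho .
\]
As $\rho\to\infty$ this contradicts \eqref{plane}. Hence $p\notin Z$, so $q$ has one sign near $p$, and Lemma \ref{test} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} E. Bierstone and P. D. Milman, Semianalytic and subanalytic sets, Publ. Math. IH\'ES 67 (1988).

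\bibitem{BL} E. Bl{\aa}sten and H. Liu, Recovering piecewise constant refractive indices by a single far-field pattern, Inverse Problems 36 (2020).

\bibitem{BPS} E. Bl{\aa}sten, L. P\"aiv\"arinta and J. Sylvester, Corners always scatter, Comm. Math. Phys. 331 (2014).

\bibitem{Ca} C. I. C\^arstea, The Calder\'on problem for piecewise polynomial anisotropic conductivities on partitions with many flat faces, arXiv:2606.15977.

\bibitem{CHN} C. I. C\^arstea, N. Honda and G. Nakamura, Uniqueness in the inverse boundary value problem for piecewise homogeneous anisotropic elasticity, SIAM J. Math. Anal. 50 (2018).

\bibitem{CK} D. Colton and R. Kress, {\it Inverse Acoustic and Electromagnetic Scattering Theory}, 3rd ed., Springer, 2013.

\bibitem{Ek} I. Ekeland, On the variational principle, J. Math. Anal. Appl. 47 (1974).

\bibitem{ER} G. Eskin and J. Ralston, The inverse backscattering problem in three dimensions, Comm. Math. Phys. 124 (1989).

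\bibitem{GU} A. Greenleaf and G. Uhlmann, Recovering singularities of a potential from singularities of scattering data, Comm. Math. Phys. 157 (1993).

\bibitem{Ik1} M. Ikehata, Enclosing a polygonal cavity in a two-dimensional bounded domain from Cauchy data, Inverse Problems 15 (1999).

\bibitem{Ik2} M. Ikehata, The enclosure method for inverse obstacle scattering problems with dynamical data over a finite time interval, Inverse Problems 26 (2010).

\bibitem{Jo} M. S. Joshi, Recovering the total singularity of a conormal potential from backscattering data, Ann. Inst. Fourier 48 (1998).

\bibitem{KS} M. Kashiwara and P. Schapira, {\it Sheaves on Manifolds}, Springer, 1990.

\bibitem{KV} R. V. Kohn and M. Vogelius, Determining conductivity by boundary measurements II. Interior results, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Li} P.-L. Lions, {\it Generalized Solutions of Hamilton--Jacobi Equations}, Pitman, 1982.

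\bibitem{MPS} S. Ma, L. Potenciano-Machado and M. Salo, Fixed angle inverse scattering for sound speeds close to constant, SIAM J. Math. Anal. 55 (2023).

\bibitem{ORS} L. Oksanen, Rakesh and M. Salo, Rigidity in fixed angle inverse scattering for Riemannian metrics, preprint, 2024.

\bibitem{OA} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, 2026, github.com/openai/math.

\bibitem{RS1} Rakesh and M. Salo, The fixed angle scattering problem and wave equation inverse problems with two measurements, Inverse Problems 36 (2020).

\bibitem{RS2} Rakesh and M. Salo, Fixed angle inverse scattering for almost symmetric or controlled perturbations, SIAM J. Math. Anal. 52 (2020).

\bibitem{RU} Rakesh and G. Uhlmann, Uniqueness for the inverse backscattering problem for angularly controlled potentials, Inverse Problems 30 (2014).

\bibitem{Ro} R. T. Rockafellar, {\it Convex Analysis}, Princeton University Press, 1970.

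\bibitem{St1} P. Stefanov, A uniqueness result for the inverse back-scattering problem, Inverse Problems 6 (1990).

\bibitem{St2} P. Stefanov, Generic uniqueness for two inverse problems in potential scattering, Comm. Partial Differential Equations 17 (1992).

\bibitem{SU} P. Stefanov and G. Uhlmann, Inverse backscattering for the acoustic equation, SIAM J. Math. Anal. 28 (1997).

\bibitem{Va} S. R. S. Varadhan, On the behavior of the fundamental solution of the heat equation with variable coefficients, Comm. Pure Appl. Math. 20 (1967).

\end{thebibliography}

\end{document}
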